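\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\textbf{Remark}}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\C{\mathcal C}
\def\D{\mathcal D}
\def\N{\mathcal N}
\def\la{\langle}
\def\ra{\rangle}
\def\ep{\varepsilon}
\def\e{\mathbf e}
\def\y{\mathbf y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Blow-up surfaces of semilinear waves and the measure of their singular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study arbitrary blow-up solutions of the focusing wave equation with a subconformal power in dimensions $N=2,3$. We prove that the blow-up surface is spacelike and $C^1$ outside a closed rectifiable set of locally finite $(N-1)$-dimensional Hausdorff measure. In particular the characteristic set has locally finite measure, as predicted by Merle and Zaag. The same holds for $N\ge4$ and $p<N/(N-2)$.
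\end{abstract}
\maketitle

\section{Introduction}

Our starting point is the Liouville theorem of Dou, Sun, Wang and Zhu \cite{DSWZ} for an elliptic operator that degenerates on the boundary of a half space. The same operator governs the self-similar blow-up of semilinear waves. We use its hidden hyperbolic symmetry to answer a question of Merle and Zaag on characteristic points (Theorem \ref{main}).

We write $\la X,Y\ra=X_0Y_0-X'\cdot Y'$ on $\R^{1+N}$, and $|Y|$ for the Euclidean norm. The hyperbolic space is $\HH=\{\la h,h\ra=1,\ h_0>0\}$, with distance $d$ and origin $\e=(1,0)$.

\subsection{The blow-up surface}
Consider real solutions of
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u=f(u):=|u|^{p-1}u,\qquad (u,\partial_tu)|_{t=0}\in H^1_{loc}\times L^2_{loc}(\R^N),
\end{equation}
where
\begin{equation}\label{range}
N\ge2,\qquad 1<p<\frac{N+3}{N-1},\qquad (N-2)p<N.
\end{equation}
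For $N=2,3$ the last condition is automatic. Energy estimates and finite speed of propagation give a maximal solution on a domain $\{0\le t<T(x)\}$, where either $T\equiv\infty$ or $T$ is $1$-Lipschitz. In the second case the graph $\Gamma$ of $T$ is the blow-up surface. A point $x_0$ is \emph{non-characteristic} if $T(x)\ge T(x_0)-\vartheta|x-x_0|$ near $x_0$ for some $\vartheta<1$, and \emph{characteristic} otherwise.

Caffarelli and Friedman \cite{CF} proved that $\Gamma$ is spacelike and $C^1$ for $N\le3$ under restrictions on the data. For $N=1$ and all data, Merle and Zaag showed that $T$ is $C^1$ away from the characteristic points \cite{MZ08}, that such points occur \cite{MZ12a}, and that they are isolated \cite{MZ12b}. In a remark after \cite[Theorem 1]{MZ12b} they proposed the extension to $N\ge2$: a bound on the $(N-1)$-dimensional measure of the characteristic set. Vel\'azquez \cite{V} had proved such a bound for blow-up sets of the heat equation.

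For $N\ge2$, Merle and Zaag found the blow-up rate \cite{MZ03}. They also proved that the non-characteristic points whose profile is a Lorentz transform of the ODE solution form an open set on which $T$ is $C^1$ \cite{MZ15}, leaving open whether this set is always nonempty. More recent work treats the stability of ODE-type blow-up surfaces (Kadar and Li \cite{KL}) and soliton resolution at blow-up (Zaag \cite{Z}). To our knowledge, the measure bound has remained open in every dimension $N\ge2$.

\begin{theorem}\label{main}
Assume \eqref{range}, and let $u$ be a solution of \eqref{nlw} with $T\not\equiv\infty$. There is a closed set $\mathcal S\subset\R^N$ with the following properties.

\noindent 1). On $\R^N\setminus\mathcal S$, $T$ is $C^1$ and $|\nabla T|<1$. In particular $\mathcal S$ contains all characteristic points.

\noindent 2). $\mathcal S$ is countably $(N-1)$-rectifiable, and $\mathcal H^{N-1}(\mathcal S\cap K)<\infty$ for every compact $K$.
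\end{theorem}

\begin{remark}
The exponent $N-1$ is sharp, since the solutions of \cite{MZ12a}, viewed on $\R^N$, have hyperplanes of characteristic points. We do not treat the range $N\ge4$, $\frac N{N-2}\le p<\frac{N+3}{N-1}$, because our linear estimates use $H^1\subset L^{2p}$.
\end{remark}

\begin{remark}
The proof shows that at $\mathcal H^{N-1}$-almost every point of $\mathcal S$ all profiles are Lorentz transforms of ODE solutions. This disagrees with the description in \cite{MZ18} of the edges of a pyramidal blow-up surface, where genuinely two-dimensional profiles are asserted along whole segments. The obstruction is Lemma \ref{split}. No result of \cite{MZ18} is used here.
\end{remark}

\subsection{A degenerate operator}
Put
\[
a=\frac2{p-1},\qquad \gamma=2a-N+1>0,\qquad A=-\Delta_\HH+a(a-N+1).
\]
A function $w(\tau h)=\tau^{-a}\phi(h)$ on the future cone solves the wave equation exactly when
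\begin{equation}\label{stat}
A\phi=f(\phi)\quad\text{on }\HH.
\end{equation}
In the half space model with height $\varrho$, the substitution $\phi=\varrho^a\varphi$ gives $-\dv(\varrho^\alpha\nabla\varphi)=\varrho^\alpha f(\varphi)$ with $\alpha=\gamma+1$. This is the critical equation of \cite{DSWZ} with equal weights. The idea of \cite{DSWZ} is to move spheres centered on the degenerate boundary, which makes a positive solution radial in $\HH$, and then to solve an ODE. Here it identifies the profiles of least energy and produces an energy gap. The set $\mathcal S$ consists of the points above the gap.

At a point of $\mathcal S$ several profiles may drift apart in $\HH$, and the regions they occupy are far from Euclidean balls. The rectifiable Reifenberg method of Naber and Valtorta \cite{NV} therefore does not apply directly. We replace it by two statements.
\begin{itemize}
\item At scale $r$, the solution is invariant in $N-1$ directions up to a power of $r$, except on a part of $\mathcal S$ covered by $r^{-(N-1)+\theta_1}$ balls of radius $r$ (Proposition \ref{saving}).
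\item Where this invariance holds, $\mathcal S$ has a bounded number of sheets, and each branching costs a fixed amount of energy (Proposition \ref{sheets}).
\end{itemize}

Several tools are borrowed. Hyperbolic coordinates for \eqref{nlw} appear in Tataru \cite{T}, and decompositions of damped waves in Feireisl \cite{F}. Our a priori bound adapts \cite{AM,MZ03}. We also use the Lyapunov function of Haraux and Jendoubi \cite{HJ}, the idea of determining modes \cite{FP}, Simon's three-interval argument \cite{S}, and the sorting of points by scales of Cheeger and Naber \cite{CN}.

Section 2 classifies the positive profiles, and Section 3 sets up the similarity variables. Part 1) of Theorem \ref{main} is proved in Section 4. Section 5 contains linear estimates, Section 6 the covering argument, and Section 7 the proof of part 2). Two technical proofs are left to the Appendix.

\section{Classification results}

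Since $-\Delta_\HH\ge(N-1)^2/4$, we have $A\ge\gamma^2/4$, and $\|v\|=(Av,v)^{1/2}$ is equivalent to the $H^1$ norm. Let
\[
J(v)=\tfrac12\|v\|^2-\tfrac1{p+1}\|v\|_{p+1}^{p+1}.
\]
A \emph{profile} is a nonzero $H^1$ solution of \eqref{stat}. By subcritical elliptic regularity it is $C^2$ and tends to $0$ at infinity. The \emph{ground states} are the profiles $\pm Q_\xi$, where
\[
Q_\xi(h)=\kappa_0\la\xi,h\ra^{-a},\qquad \kappa_0^{p-1}=a(a+1),\qquad \xi\in\HH.
\]
Write $Q=Q_\e$ and $J_0=J(Q)$.

\begin{proposition}\label{liouville}
Every positive profile is one of the $Q_\xi$.
\end{proposition}

This follows from \cite[Theorem 1.6]{DSWZ} unless $N=2$ and $\alpha<\sqrt2$; see also \cite{MS}. We treat the ODE by an identity of Obata type \cite{O}, which covers all cases.

\begin{proof}
\textbf{Step 1: moving spheres.} The hemispheres of \cite{DSWZ} are hyperplanes of $\HH$. Fix a geodesic. Let $\Sigma_\lambda$ be the half space beyond the orthogonal hyperplane at arclength $\lambda$, and let $\phi_\lambda$ be the reflection of $\phi$ in that hyperplane. Testing with $z_\lambda=(\phi-\phi_\lambda)_+1_{\Sigma_\lambda}$ gives
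\[
\|z_\lambda\|^2\le p\int\phi^{p-1}z_\lambda^2\le C\|\phi\|^{p-1}_{L^{p+1}(\{z_\lambda>0\})}\|z_\lambda\|^2.
\]
So $z_\lambda=0$ for large $\lambda$. Let $\lambda_0$ be the infimum of the values beyond which $z_\lambda$ vanishes. It is finite because $\phi\in L^2\setminus\{0\}$. If $\phi\not\equiv\phi_{\lambda_0}$, the strong maximum principle gives $\phi<\phi_{\lambda_0}$ in $\Sigma_{\lambda_0}$. Then $1_{\{z_\lambda>0\}}\to0$ a.e.\ as $\lambda\to\lambda_0$, so $z_\lambda=0$ near $\lambda_0$, a contradiction.

Thus each geodesic is orthogonal to a hyperplane of symmetry. All these hyperplanes contain the circumcenter of the compact set of maximum points of $\phi$. Hence $\phi$ is radial about that point, which we take to be $\e$.

\textbf{Step 2: the ODE.} Let $\rho=d(\cdot,\e)$. Radial $H^1$ functions are $O(e^{-(N-1)\rho/2})$, so $\phi$ solves a linear ODE whose coefficients converge exponentially. By Levinson's theorem this ODE has solutions asymptotic to $e^{-a\rho}$ and $e^{(a-N+1)\rho}$. The second is not in $L^2(\HH)$. Hence $\phi\sim ce^{-a\rho}$ with $c>0$, and $q=a+\phi'/\phi\to0$. Integrating $q'=(\gamma-q)q+O(e^{-2\rho})$ from infinity gives $q,q'=O(e^{-2\rho})$.

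Write $\phi=\kappa_0\psi^{-a}$, $B=\nabla^2\psi-\psi g_\HH$, $b=\operatorname{tr}B$ and $m=2a+2>N$. The equation reads
\[
\psi b=(a+1)(|\nabla\psi|^2-\psi^2+1).
\]
Differentiation gives $\psi\nabla b=(mB-bg_\HH)\nabla\psi$, and commuting derivatives gives $\dv B=\nabla b$. So $\psi^{1-m}(mB-bg_\HH)$ is divergence free. The field $X=h_0\nabla\psi-\psi\nabla h_0$ has symmetrized derivative $h_0B$. Therefore
\[
\dv\big(\psi^{1-m}(mB-bg_\HH)X\big)=h_0\psi^{1-m}(m|B|^2-b^2)\ge(m-N)h_0\psi^{1-m}|B|^2.
\]
We have $\psi\sim c'e^\rho$, $B=O(e^{-\rho})$ and $X=O(1)$, so the flux through large spheres tends to $0$. Thus $B=0$ and $\psi=\cosh\rho$.
\end{proof}

\begin{lemma}\label{gap}
(i) A profile which is not a ground state has $J\ge2J_0$.

(ii) $A-pQ^{p-1}$ has one negative eigenvalue, $-(1+\gamma)$, with eigenfunction $\Upsilon=h_0^{-a-1}$. Its kernel is spanned by the derivatives of $Q_\xi$ in $\xi$ at $\e$.
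\end{lemma}

\begin{proof}
(i) A minimizing sequence for $\|v\|/\|v\|_{p+1}$ has, after normalization and isometries, a nonzero weak limit. By the Brezis--Lieb lemma this limit is a minimizer. By Proposition \ref{liouville}, $Q$ is then a minimizer. If $\phi$ changes sign, then $\|\phi_\pm\|^2=\|\phi_\pm\|_{p+1}^{p+1}$, so $\|\phi_\pm\|\ge\|Q\|$. Finally $J(\phi)=\frac{p-1}{2(p+1)}\|\phi\|^2$.

(ii) In the coordinates $y=h'/h_0$,
\[
A(h_0^{-a}\varphi)=h_0^{-a-2}\big[(y\cdot\nabla+a)(y\cdot\nabla+a+1)-\Delta_y\big]\varphi.
\]
The operator in brackets is symmetric in $L^2(Q^{p+1}dh)$ and preserves the degree of polynomials, which are dense. So the eigenvalues of $Av=\lambda Q^{p-1}v$ are $\frac{(a+j)(a+j+1)}{a(a+1)}$, $j\ge0$. The first is $1$ and is simple. The second is $p$, with eigenfunctions $Qy_i$. Differentiating the ODE solution in time gives $\Upsilon$.
\end{proof}

For a profile $\phi$ with homogeneous extension $w$, let $V(\phi)=\{Y:\ Y\cdot\partial w\equiv0\}$.

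\begin{lemma}\label{split}
(i) $V(\phi)$ is spacelike. If $\dim V(\phi)\ge N-1$, then $\phi=\pm Q_\xi$ and $V(\phi)=\xi^\perp$.

(ii) Let $\phi'$ be a profile or zero, and suppose $w'(Z+Y)=w(Z)$ whenever both sides are defined. Then $\phi'=\phi$ and $Y\in V(\phi)$.
\end{lemma}

\begin{proof}
(i) We have $|w(Z)|\le C\la Z,Z\ra^{-a/2}$. If $Y\ne0$ is future causal, then $w(Z+\lambda Y)\to0$ as $\lambda\to\infty$, so $Y\notin V(\phi)$. If $\dim V(\phi)\ge N-1$, then after a Lorentz transformation $w$ depends only on $(Z_0,Z_1)$. The restriction of $\phi$ to the corresponding geodesic tends to $0$ and solves $-\phi''+a^2\phi=f(\phi)$. It is therefore a translate of $\pm\kappa_0\cosh^{-a}$.

(ii) By homogeneity $w'(Z+Y/\lambda)=w(Z)$ for large $\lambda$. Let $\lambda\to\infty$, and then differentiate in $1/\lambda$.
\end{proof}

\section{Hyperbolic similarity variables}

By finite speed of propagation we may assume that the data have compact support. Then $t_*=\inf T>0$. Let $U=\chi(t)u$, where $\chi$ is smooth, $\chi=0$ for $t\le t_*/4$ and $\chi=1$ for $t\ge t_*/2$. Then $\Box U=f(U)+G$ with $G\in L^2(\R^{1+N})$ of compact support.

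A \emph{vertex} is a point of $\D=\{t\le T(x)\}$ in a fixed, arbitrarily large, bounded set. All constants and all $o(\cdot)$ terms are uniform in the vertex. Set
\[
v_P(s,h)=e^{-as}U(P-e^{-s}h),\qquad g_P(s,h)=e^{-(a+2)s}G(P-e^{-s}h).
\]
For $X=P-\tau h$ and $\tau=e^{-s}$ we have $dX=\tau^{N+1}ds\,dh$. Hence
\begin{equation}\label{kg}
v_{ss}+\gamma v_s+Av=f(v)+g,\qquad \int e^{(\gamma+2)s}\|g\|_2^2\,ds\le C.
\end{equation}
Both $v$ and $g$ are supported in $\{h_0\le Ce^s\}$. The right side is in $L^2_{loc}(\R;L^2)$, so $v\in C(\R;H^1)\cap C^1(\R;L^2)$. The energy
\[
E_P(s)=\tfrac12\|v_s\|_2^2+J(v)+\tfrac1{2\gamma}\int_s^\infty\|g\|_2^2
\quad\text{satisfies}\quad E_P'\le-\tfrac\gamma2\|v_s\|_2^2.
\]
The next proposition and Lemma \ref{decomp} are proved in the Appendix.

\begin{proposition}\label{apriori}
There is $M$ such that $\|v_P(s)\|+\|\partial_sv_P(s)\|_2\le M$ for all $P$ and $s$.
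\end{proposition}

If $\Lambda$ is a Lorentz transformation with $\Lambda\e=h$, put $|Y|_h=|\Lambda^{-1}Y|$. Then $|Y|_h\le e^{d(h,k)}|Y|_k$.

Let $s_n\to\infty$ and $\Lambda_n\e=h_n$. A subsequence of $v_{P_n}(s_n+s,\Lambda_nh)$ converges in $C_{loc}(\R;L^2_{loc})$ to an entire solution of \eqref{kg} with $g=0$ and the same bound. We call it the \emph{limit in the frame} $(s_n,h_n)$. Suppose that $e^{s_n}\Lambda_n^{-1}(P_n'-P_n)\to Y$. The limits for $P_n$ and $P_n'$, written as functions $w(e^{-s}h)=e^{as}v(s,h)$, come from the same rescalings of $U$. So
\begin{equation}\label{compat}
w'(Z+Y)=w(Z)\quad\text{whenever both sides are defined.}
\end{equation}

We call $P$ \emph{$n$-quiet} at $s$ if $s\ge2n$ and $E_P(s-n)-E_P(s+n)\le1/n$. The positive times at which this fails lie in at most $C(n)$ unit intervals. A sequence $(P_n,s_n)$ is \emph{quiet} if $P_n$ is $m_n$-quiet at $s_n$ for some $m_n\to\infty$. All its limits are then stationary.

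\begin{lemma}\label{decomp}
Along a subsequence of a quiet sequence there are profiles $\phi^1,\dots,\phi^k$, $k\ge0$, and isometries $\Lambda_n^i$ whose centers $h_n^i=\Lambda^i_n\e$ diverge from each other, such that
\[
\Big\|v_{P_n}(s_n)-\sum_i\phi^i\circ(\Lambda_n^i)^{-1}\Big\|_2\to0,\qquad E_{P_n}(s_n)\to\sum_iJ(\phi^i).
\]
The same holds for a bounded entire solution along any $s_n\to\pm\infty$.
\end{lemma}

By Lemma \ref{gap}, $\Theta(P)=\lim_{s\to\infty}E_P(s)$ belongs to $\{0,J_0\}\cup[2J_0,\infty)$.

We next locate the part of $\HH$ where the nonlinearity matters. Solutions of $y_{ss}+\gamma y_s+Ay=Wy$ decay exponentially in $H^1\times L^2$ and in $L^2\times H^{-1}$ when $W=0$. By Duhamel's formula this persists if $\|W(s)\|_{H^1\to L^2}\le\ep_*$, for a small $\ep_*>0$.

Call $\|v\|_{L^2(B(h,1))}$ the \emph{mass} of $v$ at $h$. Suppose $\|v\|\le M$, and let $\Omega$ be a set on which the mass is at most $c$. Cover $\Omega$ by unit balls with bounded overlap. As $2p$ is a subcritical Sobolev exponent, H\"older's inequality and interpolation give
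\begin{equation}\label{small}
\big\||v|^{p-1}1_\Omega\big\|_{H^1\to L^2}\le Cc^{\vartheta}\quad\text{for some }\vartheta>0.
\end{equation}
Fix $c_0$ such that the right side is at most $\ep_*/(2p)$ for $c=3c_0$, and such that $Q$ has mass at least $3c_0$ at $\e$. Every profile of norm at most $M$ then has mass greater than $3c_0$ somewhere. The \emph{core} $\C_P(s)$ is the set where $v_P(s)$ has mass at least $c_0$. Define
\[
\|Y\|_{P,s}=e^s\max_{h\in\C_P(s)}|Y|_h,
\]
with the value $0$ if the core is empty.

\begin{lemma}\label{core}
There is $R$ such that the following hold.

(i) A profile of norm at most $M$, with mass at least $c_0$ at $h$, has mass at least $2c_0$ at a point of $B(h,R)$.

(ii) If $s\ge R$ and $h\in\C_P(s)$, then $B(h,R)$ meets $\C_P(r)$ for some $r\in[s-R,s-1]$.

(iii) As $\sigma\to\infty$, $d(h,\e)=o(\sigma)$ for $s\le\sigma$ and $h\in\C_P(s)$. So $\|Y\|_{P,s}=e^{s+o(\sigma)}|Y|$ if the core is nonempty.
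\end{lemma}

\begin{proof}
If (i) fails, a weak limit is a profile whose mass never exceeds $2c_0$. If (ii) fails, we get a nonzero bounded entire solution whose mass is at most $c_0$ for $s\le-1$. By the choice of $c_0$ it vanishes for $s\le-1$, and hence always.

For (iii), fix $L$. By (i) and compactness there is $n$ with this property: if $P$ is $n$-quiet at $s$ and $h\in\C_P(s)$, then $B(h,R)$ meets $\C_P(s-L)$. Go backwards in time, using this at $n$-quiet times and (ii) at the others. We obtain $d(h,\e)\le R\sigma/L+C(L)$.
\end{proof}

\section{Regularity outside the singular set}

\begin{lemma}\label{depth}
Let $P$ and $P+Y$ be vertices, with $Y$ future causal. If $h\in\C_P(r)$ for all $r\in[s,s+1]$, then $e^s\la Y,h\ra\le C$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of points $P-\tau k$ with $e^{-s-1}\le\tau\le e^{-s}$ and $k\in B(h,1)$. Their Lorentzian distance $\tau'$ to $P+Y$ satisfies $\tau'^2=\tau^2+2\tau\la Y,k\ra+\la Y,Y\ra$, so it varies by a bounded factor on $\Omega$. Note that $|v|^{p+1}ds\,dh=\tau^\gamma|U|^{p+1}dX$. The hypothesis gives $\int_\Omega\tau^\gamma|U|^{p+1}\ge c$, and Proposition \ref{apriori} gives $\int_\Omega\tau'^\gamma|U|^{p+1}\le C$. So $\tau'\le C\tau$ on $\Omega$.
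\end{proof}

\begin{lemma}\label{uniform}
Let $P_0\in\Gamma$ and $\Theta(P_0)=kJ_0$ with $k\in\{0,1\}$. Suppose $\Theta\ge kJ_0$ on $\Gamma$. Then, uniformly for $P\in\Gamma$ near $P_0$, we have $E_P(s)\to kJ_0$ and $\|\partial_sv_P\|_2\to0$, and $v_P(s)$ approaches in $H^1$ either $0$ (if $k=0$) or the set of ground states (if $k=1$).
\end{lemma}

\begin{proof}
Translations are continuous in $H^1_{loc}$, so $\int_s^{s+1}E_P$ is continuous in $P$ up to an error $O(e^{-2s})$. Hence $E_P(s_1)\le(k+\frac12)J_0$ near $P_0$, for some $s_1$. Given $P_n$ in this neighborhood and $s_n\to\infty$, apply Lemma \ref{decomp} at quiet times in $[s_n/2,s_n]$. This gives $E_{P_n}(s_n)\to kJ_0$. So every such sequence is quiet, and the stated convergence of $v_P$ holds in $L^2$ and $L^{p+1}$. Convergence of the energy gives the rest.
\end{proof}

Write $P_x=(T(x),x)$.

\begin{proposition}\label{positive}
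$\Theta\ge J_0$ on $\Gamma$.
\end{proposition}

\begin{proof}
Call $x_0$ \emph{exposed} if $T(x)+|x-x_0|>T(x_0)$ for all $x\ne x_0$.

\textbf{Step 1: $\Theta>0$ at exposed points.} Suppose $\Theta(P_{x_0})=0$. Take a closed ball $B$ about $x_0$ on which Lemma \ref{uniform} applies. Take $\vartheta<1$ such that $T+\vartheta|\cdot-x_0|>T(x_0)$ on $\partial B$. This function has an interior minimum point $x_1$, and $T(x)\ge T(x_1)-\vartheta|x-x_1|$ on $B$. Fix $\vartheta<b<b'<1$. For small $r$ the cylinder
\[
\Omega_r=\{|x-x_1|\le r,\ br\le T(x_1)-t\le b'r\}
\]
is covered by a bounded number of sets
\[
\{2|x-z|\le T(z)-t,\ (b-\vartheta)r\le T(z)-t\le2r\},\qquad z\in B.
\]
Hence $r^{2a-N-1}\int_{\Omega_r}(u^2+r^2|\partial u|^2)\to0$. On some time slice of $\Omega_r$ the data, rescaled to the unit ball, are small in $H^1\times L^2$. So $u$ exists in the whole cone over that slice. This gives $T(x_1)\ge T(x_1)+(1-b')r$, which is absurd.

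\textbf{Step 2: all points are exposed.} Suppose $x$ is not. In the compact set $\{z:T(z)+|z-x|=T(x)\}$ take $z$ farthest from $x$. Then $z$ is exposed, and $Y=P_x-P_z\neq0$ is future null. By Step 1 and Lemma \ref{decomp}, Lemma \ref{depth} applies to $P_z$ along some $(s_n,h_n)$ with $s_n\to\infty$. But $e^{s_n}\la Y,h_n\ra\to\infty$ by Lemma \ref{core}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 1)]
Let $\mathcal S=\{x:\Theta(P_x)\ge2J_0\}$. Its complement is $\{\Theta=J_0\}$, which is open by Lemma \ref{uniform}. We work near a point of the complement, with $s$ large.

Write $v=\pm Q_\xi+y$ with $\|y\|$ minimal. Lemma \ref{gap}(ii) and the Fredholm alternative give $\|y\|\le C\|J'(v)\|_{H^{-1}}$. So $J(v)-J_0\le C\|J'(v)\|^2_{H^{-1}}$. By \eqref{kg},
\[
\tfrac d{ds}(J'(v),A^{-1}v_s)\le C\|v_s\|_2^2-c\|J'(v)\|_{H^{-1}}^2+C\|g\|_2^2.
\]
Put $D=\|v_s\|_2^2+\|J'(v)\|^2_{H^{-1}}$ and, for small $\ep$,
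\[
\Phi=E-J_0+\ep(J'(v),A^{-1}v_s)+\int_s^\infty\|g\|_2^2.
\]
Then $\Phi'\le-cD$, $\Phi\le CD+Ce^{-2s}$ and $\Phi\to0$. Hence $\int_s^\infty D\le Ce^{-2\mu s}$ for some $\mu\in(0,1)$. It follows that
\[
\|v_{P_x}(s)\mp Q_{\xi(x)}\|_2\le Ce^{-\mu s}
\]
locally uniformly in $x$. The support property of $v$ shows that $\xi(x)$ is locally bounded.

Let $r=|x-z|$ be small. On the unit ball about $10\e$, the function $r^aU(P_x-rZ)$ is within $Cr^\mu$ in $L^2$ of both
\[
\pm\kappa_0\la\xi(x),Z\ra^{-a}\quad\text{and}\quad\pm\kappa_0\la\xi(z),Z+(P_z-P_x)/r\ra^{-a}.
\]
The two affine functions lie between positive constants, so their coefficients differ by $O(r^\mu)$. That is,
\[
|\xi(x)-\xi(z)|\le Cr^\mu,\qquad|\la\xi(z),P_z-P_x\ra|\le Cr^{1+\mu}.
\]
So $T$ is $C^1$, and $\nabla T=\xi'/\xi_0$ has length less than $1$.
\end{proof}

From now on $S$ is a compact part of $\{P_x:x\in\mathcal S\}$, contained in the interior of the bounded set used to define vertices.

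\section{Variation of the vertex}

Fix a vertex $P$, and let $Y^\top=Y-\la Y,h\ra h$. We study
\begin{equation}\label{zeta}
\zeta_Y=Y\cdot\partial_Pv_P=e^s\big[\la Y,h\ra(a+\partial_s)v_P-\nabla_{Y^\top}v_P\big]
\end{equation}
and, when $P'=P+Y$ is a vertex, $z=v_{P'}-v_P$. Let $y$ be either function. It solves
\[
y_{ss}+\gamma y_s+Ay=Wy+\partial_sg_1+g_2,
\]
where $W=f'(v_P)$ or $W=\int_0^1f'(v_P+\lambda z)d\lambda$. For $\zeta_Y$,
\[
g_1=e^s\la Y,h\ra g,\qquad g_2=(a+1)g_1-e^s\nabla_{Y^\top}g.
\]
For $z$ we average these terms over the segment from $P$ to $P'$. On their support $|Y|_h\le Ce^s|Y|$. So by \eqref{kg} the norm of $(g_1,g_2)$ in $L^2((s,s+1);L^2\times H^{-1})$ is at most $Ce^{(1-3\delta)s}|Y|$, where $\delta=\min\{\gamma/6,1/4\}$.

We measure $\y=(y,y_s-g_1)$ in $L^2\times H^{-1}$, and set
\[
[y](s)=\|\y(s)\|+e^{(1-2\delta)s}|Y|.
\]
Gronwall's inequality gives $C_1\ge1$ such that
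\begin{equation}\label{crude}
[y](s')\le Ce^{C_1(s'-s)}[y](s),\qquad 0\le s\le s'.
\end{equation}
Let $\C=\C_P$ for $\zeta_Y$, and $\C=\C_P\cup\C_{P'}$ for $z$. Outside $\C$ the potential has norm at most $\ep_*$. Treating $W1_\C y$ as a source, we find
\begin{equation}\label{determ}
[y](\sigma)\le C\sup_{s\le\sigma}\Big(\int_{s-1}^s\|y(r)\|^2_{L^2(\C(r))}dr\Big)^{1/2}+Ce^{(1-2\delta)\sigma}|Y|.
\end{equation}

We use the following change of variables. Where $e^s|P''-P|_h$ is small,
\begin{equation}\label{shift}
P''-e^{-s}h=P-e^{-s'}h'\quad\text{with}\quad|s-s'|+d(h,h')\le1,
\end{equation}
and the Jacobian of $(s,h)\mapsto(s',h')$ is comparable to $1$. Write $z$ as the integral of $e^{-as}Y\cdot\partial U$ along a segment. Then \eqref{zeta}, \eqref{determ} and \eqref{shift} give
\begin{equation}\label{upper}
[y](\sigma)\le C\sup_{s\le\sigma}\big(\|Y\|_{P,s}+\|Y\|_{P',s}\big)+Ce^{(1-2\delta)\sigma}|Y|,
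\end{equation}
where the term with $P'$ is omitted for $\zeta_Y$. If the supremum is not small, one uses $\|z\|_2\le C$ in place of \eqref{shift}.

Define a Hilbert norm on $\R^{1+N}$ by
\[
m_{P,\sigma}(Y)^2=\int_{-\infty}^\sigma\|\zeta_Y\|_2^2\,ds+e^{2(1-2\delta)\sigma}|Y|^2.
\]
It is continuous in $P$ and increasing in $\sigma$. By \eqref{crude}, \eqref{determ} and \eqref{upper},
\begin{equation}\label{mgrowth}
m_{P,\sigma}(Y)\le e^{\sigma+o(\sigma)}|Y|,\qquad m_{P,\sigma'}\le Ce^{C_1(\sigma'-\sigma)}m_{P,\sigma}\quad(\sigma'\ge\sigma).
\end{equation}

Fix a smooth nonzero $\psi\ge0$, radial in $h$, with support in $(0,1)\times B(\e,1)$. Let $\psi_{s,h}$ be its translate to $(s,h)$. The integral $\iint v_P\psi_{s,h}$ is, as a function of $P$, a convolution of $U$ with a smooth kernel. Taylor's formula gives, for small $e^s|Y|_h$,
\begin{equation}\label{taylor}
\Big|\iint(z-\zeta_Y)\psi_{s,h}\Big|\le C(e^s|Y|_h)^2.
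\end{equation}

A sum $\sum\pm Q_{h_i}$ is \emph{$\ep_0$-separated} if $d(h_i,h_j)\ge1/\ep_0$ for $i\ne j$. A step $[s,s+L_0]$ is \emph{fast} for $y$ if $[y](s+L_0)\ge e^{(1-\delta)L_0}[y](s)$.

\begin{lemma}\label{three}
For $\eta>0$ there are $L_0,\ep_0,\ep_1,c>0$ with the following property for large $s$. Suppose that on $[s,s+2L_0]$, $v_P$ is within $2\ep_0$ in $L^2$ of a fixed $\ep_0$-separated sum. If $y=z$, suppose also $[z](s)\le\ep_1$. Then $[y](s+L_0)\le e^{(1+\eta)L_0}[y](s)$. If $[s,s+L_0]$ is fast, then so is the next step, and
\[
c[y](s+L_0)\le\min\Big\{\|y(s+2L_0)-y(s+L_0)\|_2,\ \max_i\Big|\iint y\,\psi_{s+L_0,h_i}\Big|\Big\}.
\]
\end{lemma}

\begin{proof}
Consider first the potential $pQ^{p-1}$ with no source. By Lemma \ref{gap}(ii) and the spectral theorem, $\y(r)=be^r(\Upsilon,\Upsilon)+O(\|\y(0)\|)$ for $r\ge0$, with $|b|\le C\|\y(0)\|$.

In general the number of centers is bounded in terms of $M$. Cut $\y(s)$ into pieces supported in $B(h_i,\frac1{4\ep_0}+1)$ and a piece vanishing on all the balls $B(h_i,\frac1{4\ep_0})$. Evolve the $i$-th piece with the potential $pQ_{h_i}^{p-1}$, and the last piece with no potential. The supports spread at unit speed. On each of them, $W$ differs from the potential used by an operator whose norm tends to $0$ with $\ep_0,\ep_1$, for fixed $L_0$. The source contributes at most $C(L_0)e^{-\delta s}[y](s)$. Therefore
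\[
\Big\|\y(s+r)-e^r\sum_ib_i(\Upsilon_i,\Upsilon_i)\Big\|+\max_i|b_i|\le C_2[y](s),\qquad0\le r\le2L_0,
\]
where $\Upsilon_i$ is $\Upsilon$ centered at $h_i$, and $C_2$ is independent of $L_0$. For large $L_0$ this gives the first assertion. If the step is fast, then
\[
e^{L_0}\max|b_i|\ge c'[y](s+L_0)\ge c'e^{(1-\delta)L_0}[y](s),
\]
with $c'$ independent of $L_0$. So the sum dominates the error for $L_0\le r\le2L_0$, and the other assertions follow.
\end{proof}

\section{Covering of the singular set}

Call $P$ \emph{ground} at $s$ if $v_P(s)$ is within $\ep_0$ in $L^2$ of an $\ep_0$-separated sum.

\begin{lemma}\label{onestep}
There are $C_*$ and $c_1=c_1(\ep_0)>0$ such that, for each $L\geq 1$ and all large $n$, the following holds. Let $P\in S$ be $n$-quiet at $s$. Let $F$ be the set of $P'\in S$ that are $n$-quiet at $s$ and satisfy
\[
\|P'-P\|_{P,s}\le1,\qquad |E_{P'}(s)-E_P(s)|\le J_0/2.
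\]
Put $q=2$ if $P$ is ground at $s$, and $q=3$ otherwise.

(a) $C_*^{-1}\le e^{s-r}\|Y\|_{P',r}/\|Y\|_{P,s}\le C_*$ for $P'\in F$, $|r-s|\le L$ and $Y\ne0$.

(b) In the norm $\|\cdot\|_{P,s}$, $F-P$ lies within $e^{-L}$ of a subspace of codimension $q$.

(c) $m_{P,s}\ge c_1\|\cdot\|_{P,s}$ on some subspace of dimension $q$.
\end{lemma}

\begin{proof}
Take counterexamples $(P_n,s_n)$ with $n\to\infty$, and with $c_1\to0$ in the case of (c). Apply Lemma \ref{decomp}. The cores stay at bounded Hausdorff distance from the set of centers. So $\|Y\|_{P_n,s_n}$ is comparable to the length of
\[
\iota_nY=\big(e^{s_n}(\Lambda_n^i)^{-1}Y\big)_{i\le k}.
\]
The ranges of $\iota_n$ converge to a space $\mathbf L$ of dimension $N+1$. Put $\mathbf V=\mathbf L\cap\prod_iV(\phi^i)$. On $\mathbf L$, the value $\la Y^i,Y^i\ra$ does not depend on $i$. Each $V(\phi^i)$ is spacelike, so each projection $\mathbf V\to V(\phi^i)$ is injective.

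If some $\phi^i$ is not a ground state, then $\dim\mathbf V\le N-2$ by Lemma \ref{split}. This must happen when $q=3$. Otherwise $k\ge2$, since $\Theta\ge2J_0$ on $S$. The vectors $(\Lambda_n^1)^{-1}h_n^2$ then tend to infinity in a null direction $\nu$. Since $e^{s_n}|\la Y,h_n^2\ra|\le|\iota_nY|$, we have $\la Y^1,\nu\ra=0$ on $\mathbf L$. So $\dim\mathbf V\le N-1$.

Let $P_n'\in F_n$. By \eqref{compat} and Lemma \ref{split}(ii), $P_n'$ has the limit $\phi^i$ in the frame $(s_n,h_n^i)$, and all limit points of $\iota_n(P_n'-P_n)$ lie in $\mathbf V$. This gives (b). A further profile of $P_n'$ would add at least $J_0$ to its energy. Hence $v_{P_n'}(r_n)-v_{P_n}(s_n)\to0$ in $L^2$ for $|r_n-s_n|\le L$. By Lemma \ref{core}(i) the two cores are within Hausdorff distance $R+1$, which gives (a).

For (c), take subspaces whose images under $\iota_n$ converge to a complement of $\mathbf V$ in $\mathbf L$. If $|\iota_nY_n|=1$ and $m_{P_n,s_n}(Y_n)\to0$, then the limit satisfies $Y^i\cdot\partial w^i=0$ for every $i$. So it lies in $\mathbf V$, and $Y_n$ cannot belong to these subspaces.
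\end{proof}

Let $\N_0(F,s)$ be the least number of Euclidean balls of radius $e^{-s}$ covering $F\subset S$. Let $\N(F,s)$ be the least number of \emph{boxes} $\{P':\|P'-P\|_{P,s}\le1\}$, $P\in F$, covering $F$. Suppose all points of $F$ are $n$-quiet at $s\le\sigma$, with energies within $J_0/2$ of each other. Lemma \ref{core}(iii) gives $\N(F,s)=e^{o(\sigma)}\N_0(F,s)$. Lemma \ref{onestep} gives
\begin{equation}\label{cover}
\N(F,r)\le Ce^{(N+1-q)(r-s)}\N(F,s),\qquad s\le r\le s+L,
\end{equation}
with $C$ independent of $L$. Here $q=2$ is always allowed, and $q=3$ is allowed if no point of $F$ is ground at $s$.

\begin{lemma}\label{rough}
For $F\subset S$ and $0\le s\le r\le\sigma$,
\[
\N_0(F,r)\le e^{(N-1)(r-s)+o(\sigma)}\N_0(F,s).
\]
\end{lemma}

\begin{proof}
Fix $L$ and the corresponding $n$. Sort the points of $F$ by two data: the unit intervals in $[0,\sigma]$ on which $n$-quietness fails somewhere, and the monotone function $\lfloor4E_P/J_0\rfloor$ on the integers of $[0,\sigma]$. There are at most $\sigma^{C(n)}$ classes. For each class, iterate \eqref{cover} between its exceptional intervals, and cross those with Euclidean balls. The total loss is $C^{\sigma/L}e^{o(\sigma)}$, and $L$ is arbitrary.
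\end{proof}

List the singular values of $m_{P,\sigma}$, relative to $|\cdot|$, in decreasing order. We say that $P$ is \emph{flat} at $\sigma$ if the third is at most $e^{(1-\theta)\sigma}$, where $\theta$ is given by the next proposition.

\begin{proposition}\label{saving}
There are $\theta\in(0,\delta)$ and $\theta_1>0$ such that, for large $\sigma$, the points of $S$ that are not flat at $\sigma$ are covered by $e^{(N-1-\theta_1)\sigma}$ balls of radius $e^{-\sigma}$.
\end{proposition}

\begin{proof}
Take $\eta$ small in terms of $N$ and $\delta$, then the constants of Lemma \ref{three}, and then $c_1$. Take a multiple $L$ of $2L_0$ so large that all the constants fixed so far, and their inverses, are at most $e^{\eta L}$. Take $n$ as in Lemma \ref{onestep}. We also require that, within time $2L$ of an $n$-quiet time, $v_P$ varies in $L^2$ by less than $\min\{\ep_0,c\ep_1/2\}$. Finally put $B=24(C_1+1)/\eta$.

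\textbf{Step 1: a quiet interval.} There is $K=K(n)$ such that each $E_P$ drops by at most $1/n$ on one of the intervals
\[
[\sigma-B^{j+1}\theta\sigma,\ \sigma-B^j\theta\sigma],\qquad 0\le j\le K.
\]
Choose $\theta<\delta$ with $B^{K+1}\theta\le1/2$. Let $I=[s',s'']$, where $s''=\sigma-2B^j\theta\sigma$ and $|I|$ is a multiple of $L$ between $\frac13B^{j+1}\theta\sigma$ and $\frac12B^{j+1}\theta\sigma$. Then $P$ is $n$-quiet at all times within $\theta\sigma/2$ of $I$.

Sort the non-flat points by $j$, by $\lfloor4E_P(s')/J_0\rfloor$, and by the set of times $s'+iL\in I$ at which they are ground. For each $j$ there are at most $Ce^{\eta|I|}$ classes. Let $F$ be one of them.

For $P\in F$, $s\in I$ and $r\le s$, we have $\|Y\|_{P,r}\le Ce^{-(s-r)/2}\|Y\|_{P,s}$. This follows from Lemma \ref{onestep}(a) when $r$ is within $\theta\sigma/2$ of $I$, and from Lemma \ref{core}(iii) otherwise. By \eqref{upper},
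\begin{equation}\label{local}
[\zeta_Y](s)+m_{P,s}(Y)\le C\|Y\|_{P,s},\qquad[z](s)\le C\|Y\|_{P,s},
\end{equation}
the latter when $P+Y\in F$ and $\|Y\|_{P,s}\le1$.

\textbf{Step 2: runs of ground times.} Divide $I$ into blocks of length $L$. A block is ground if its left endpoint is. Let $[s-\ell,s+\ell]$ be a maximal run of ground blocks. If it ends at $s''$, assume $2\ell\ge|I|/2$. In this step $\lesssim$ allows a factor $e^{C\eta\ell}$ with $C=C(N)$. We claim that
\begin{equation}\label{gain}
\N(F,s+\ell)\lesssim e^{(N-1-\delta/4)2\ell}\N(F,s-\ell).
\end{equation}

For each $P\in F$ there is a $3$-dimensional subspace $W_P$ on which
\begin{equation}\label{rank}
\|\cdot\|_{P,s+\ell}\lesssim m_{P,s+\ell}.
\end{equation}
If the run ends before $s''$, this is Lemma \ref{onestep}(c). Otherwise use non-flatness and \eqref{mgrowth}. The loss is then at most $e^{(2C_1+2)B^j\theta\sigma}\le e^{\eta\ell}$.

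Let $\lambda=e^{-\delta\ell/2}$, and let $P+Y\in F$ lie in the box of $P$ at time $s+\delta\ell/2$. By \eqref{local}, both $[z](r)$ and $[\zeta_Y](r)$ are $\lesssim\lambda e^{r-s}$ on $[s-\ell,s]$. In particular they are at most $\ep_1$ there. Divide the run into steps of length $L_0$.

If no step before $s$ is fast for $z$, then $[z](s)\lesssim\lambda e^{-\delta\ell}=\lambda^3$. Suppose one is fast. Both vertices are $n$-quiet, so $z$ varies by less than $c\ep_1$ during any step. Lemma \ref{three} then shows inductively that all later steps of the run are fast, with $[z]\le\ep_1$ at their endpoints. So $[z](s)\le e^{-(1-\delta)\ell}$. In both cases $[z](s)\lesssim\lambda^2$.

If no step before $s$ is fast for $\zeta_Y$, then $[\zeta_Y](s)\lesssim\lambda^3$. Otherwise the step ending at $s$ is fast. The centers $h_i$ lie in the core, so Lemma \ref{three}, \eqref{taylor} and \eqref{crude} give
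\[
[\zeta_Y](s)\le C[z](s)+C\|Y\|_{P,s}^2\lesssim\lambda^2.
\]
In either case, \eqref{local} and the growth bound of Lemma \ref{three} yield $m_{P,s+\ell}(Y)\lesssim\lambda^2e^\ell$.

Split $Y$ along $W_P$ and its $m_{P,s+\ell}$-orthogonal complement, which has dimension $N-2$. By \eqref{rank}, the component in $W_P$ has $\|\cdot\|_{P,s}$-norm $\lesssim\lambda^2$. Therefore
\[
\N(F,s+\delta\ell)\lesssim\lambda^{-(N-2)}\N(F,s+\delta\ell/2).
\]
Using \eqref{cover} on the rest of the run proves \eqref{gain}.

\textbf{Step 3: conclusion.} Use \eqref{cover} with $q=3$ on the blocks that are not ground, and with $q=2$ on a final run shorter than $|I|/2$. Together with \eqref{gain}, this gives
\[
\N(F,s'')\le e^{(N-1-\delta/8+C\eta)|I|}\N(F,s').
\]
Apply Lemma \ref{rough} on $[0,s']$ and $[s'',\sigma]$, and sum over the classes. Since $\eta$ is small and $|I|\ge\theta\sigma$, the result holds with $\theta_1=\delta\theta/16$.
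\end{proof}

For $P\in S$, apply Lemma \ref{onestep}(c) at an $n$-quiet time in $[\sigma-C(n),\sigma]$. It shows that the second singular value of $m_{P,\sigma}$ is at least $e^{\sigma-o(\sigma)}$. If $P$ is flat at a large $\sigma$, let $V_{P,\sigma}$ be the span of the $N-1$ lowest singular directions. If $P$ is flat at $\sigma+1$ as well, then by \eqref{mgrowth}
\begin{equation}\label{angle}
\angle(V_{P,\sigma},V_{P,\sigma+1})\le e^{-\theta\sigma/2}.
\end{equation}

\section{Counting the sheets}

\begin{proposition}\label{sheets}
There are $\beta>0$ and $M_0$ such that the following holds for large $\sigma$. Let $P\in S$ be flat at $\sigma$, and put $V=V_{P,\sigma}$. Let $P\in Z\subset S\cap\overline B(P,e^{-\sigma})$, and suppose
\[
\dist(P'-P'',V)\ge e^{-(1+\beta)\sigma}\quad\text{for distinct }P',P''\in Z.
\]
Then $\#Z\le M_0$. If $\#Z\ge2$, then $E_P(\sigma/2)-E_P(2\sigma)\ge J_0/4$.
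\end{proposition}

\begin{proof}
Put $b=\theta/(2C_1)$, $\beta=b/(8C_1)$ and $\sigma'=(1+2\beta)\sigma$. We argue along a sequence of counterexamples with $\sigma=\sigma_n\to\infty$. We drop the index and pass to subsequences freely. Times and points below are thus sequences.

A statement holds \emph{just before} (or \emph{just after}) a time $r$ if it holds at $r-\lambda_n$ (or $r+\lambda_n$) for all $\lambda_n\to\infty$ that grow slowly enough. Such times are quiet for any given vertex $P'$, since $E_{P'}(r+\cdot)$ subconverges to a bounded monotone function.

\textbf{Step 1: almost invariance.} Let $P_1$ be a vertex within $e^{-\sigma+o(\sigma)}$ of $P$. Let $y$ be $\zeta_Y$ formed at $P_1$, or $y=v_{P_1+Y}-v_{P_1}$ with $|Y|\le e^{-\sigma+o(\sigma)}$. By Lemma \ref{core}(iii), \eqref{shift} applies on the relevant cores up to a time $\sigma-o(\sigma)$. Up to that time \eqref{determ} gives $[y]\le Cm_{P,\sigma}(Y)$. By \eqref{crude}, for each fixed $b'>0$,
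\begin{equation}\label{slide}
\sup_{s\le(1+b')\sigma}\|y(s)\|_2\le e^{(1+C_1b')\sigma+o(\sigma)}\big(e^{-\theta\sigma}|Y|+\dist(Y,V)\big).
\end{equation}

Consider a profile of a point of $Z$ at a quiet time in $[(1-\beta)\sigma,\sigma']$, with isometries $\Lambda_n$. By \eqref{slide} it is invariant along $\lim\Lambda_n^{-1}V$. By Lemma \ref{split} it equals $\pm Q_\xi$, and this limit plane lies in $\xi^\perp$. Hence $V$ is spacelike. Let $\Pi$ be its Lorentz orthogonal complement, a timelike $2$-plane. At all such quiet times:
\begin{itemize}
\item the solution is asymptotic to a sum of $k\ge2$ ground states, centered on the geodesic $\Pi\cap\HH$;
\item the energy tends to $kJ_0$.
\end{itemize}
This geodesic contains a point $\e'$ with $d(\e',\e)=o(\sigma)$. So the projections given by $\R^{1+N}=V\oplus\Pi$ have norm $e^{o(\sigma)}$.

\textbf{Step 2: moving $Z$ into one plane.} For $P'\in Z$ choose $Y\in V$ with $P'+Y\in P+\Pi$. Suppose $P'+Y\notin\D$. Then $P_2=P'+Y-\lambda\e\in\Gamma$ for some $0<\lambda\le2|Y|$. Put $P_1=P'-\lambda\e$. By \eqref{slide}, $v_{P_2}-v_{P_1}\to0$ in $L^2$ up to time $(1+b)\sigma$. By Proposition \ref{positive}, $P_2$ has a profile at a quiet time $(1+b)\sigma-o(\sigma)$. So Lemma \ref{depth} applies to $P_1$ and $P'$, and $\lambda\le e^{-(1+b)\sigma+o(\sigma)}$.

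Since $\D$ contains the past of each of its points, in all cases
\[
\widetilde P'=P'+Y-e^{-(1+b/2)\sigma}\e'\in\D\cap(P+\Pi).
\]
By \eqref{slide}, $v_{\widetilde P'}-v_{P'}\to0$ in $L^2$ up to time $(1+3\beta)\sigma$. Thus the limits for $P',P''\in Z$ satisfy \eqref{compat} with the displacement $\widetilde P''-\widetilde P'\in\Pi$. For distinct points this displacement has length at least $e^{-(1+\beta)\sigma}$.

Consider a fixed number, at least two, of points of $Z$. We call them a \emph{group} at a time $s\in[(1-\beta)\sigma,\sigma']$ if $s$ is quiet for all of them and
\[
\|\widetilde P''-\widetilde P'\|_{P''',s}\to0\quad\text{for any members }P',P'',P'''.
\]
The members then have the same ground states. Their number is the \emph{order} of the group. The lower bound on displacements forces $\sigma'-s\to\infty$. Any fixed number of points of $Z$ form a group just after $(1-\beta)\sigma$.

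\textbf{Step 3: loss of ground states.} Let $P^0$ belong to a group of order $k$ at time $s$. Let $s^*$ be the first time in $[s,\sigma']$ at which $E_{P^0}=(k-\frac12)J_0$, or $s^*=\sigma'$ if there is none. Then $s^*-s\to\infty$.

Let $r\ge s$ and $s^*-r\to\infty$. There is a quiet time in $[r,s^*]$, and by Step 1 the energy there tends to $kJ_0$. So every such $r$ is quiet for $P^0$. Choose best approximating centers at integer times up to $s^*-r_0$, for a large constant $r_0$. Interpolate them and continue by constants. We get curves $h^i:[s,s^*]\to\Pi\cap\HH$ of speed at most $1/2$ such that
\[
\Big\|v_{P^0}(r)-\sum_{i=1}^k\pm Q_{h^i(r)}\Big\|_2\to0\quad\text{whenever }s^*-r\to\infty.
\]
Let $P'$ be another member. Put
\[
Y=\widetilde P'-\widetilde P^0,\qquad\rho_i(r)=e^r|Y|_{h^i(r)},\qquad I(P')=\{i:\rho_i(s^*)\text{ is bounded}\}.
\]
Then $\rho_i(s)\to0$ and $\frac12\le(\log\rho_i)'\le\frac32$.

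\textbf{Claim.} Just before $s^*$, $v_{P'}-\sum_{i\in I(P')}\pm Q_{h^i}\to0$ in $L^2$.

For $i\notin I(P')$ define $s_i$ by $\rho_i(s_i)=1$. Then $s_i-s\to\infty$ and $s^*-s_i\to\infty$. Collect the indices whose $s_i$ are at bounded distance from each other into batches, and treat the batches in order of time. Let $\mathcal B$ be a batch, at time $r$. Let $\mathcal R\supset\mathcal B$ be the set of all indices not in an earlier batch. Assume inductively that $E_{P'}\le\#\mathcal R\cdot J_0+o(1)$ just before $r$. This is true for the first batch.

Just before $r$ we have $\rho_i\to0$ for $i\in\mathcal R$. By \eqref{compat}, $P'$ has the corresponding ground states. By the energy bound it has no other profile. For $i\in\mathcal B$ let $v^i$ be the limit for $P'$ in the frame $(r,h^i(r))$. The preceding description shows that $v^i$ approaches the set of ground states in $L^2$ as its time variable tends to $-\infty$. By Lemma \ref{decomp}, its energy at $-\infty$ is $J_0$.

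Suppose $v^i$ is stationary. By \eqref{compat} and Lemma \ref{split}(ii), the nonzero limit of $Y$ in this frame is orthogonal to $\e$. So both null coordinates of $Y\in\Pi$ in this frame are comparable to $|Y|_{h^i(r)}$. The other centers are far away on the same geodesic, whence $\rho_j(r)\to\infty$ for all $j\ne i$. Then $\mathcal R=\{i\}$ and $\Theta(P')\le J_0+o(1)$, contrary to $P'\in S$.

So $v^i$ is not stationary. Its energy at $+\infty$ is less than $J_0$, hence zero, and $\gamma\int\|\partial_sv^i\|_2^2=J_0$. The frames for $i\in\mathcal B$ diverge from each other. By weak lower semicontinuity,
\[
E_{P'}\le(\#\mathcal R-\#\mathcal B)J_0+o(1)\quad\text{just after }r.
\]
This closes the induction. Just before $s^*$ the energy is therefore at most $\#I(P')\cdot J_0+o(1)$, and $\rho_i\to0$ for $i\in I(P')$. The claim follows.

In particular $I(P')\ne\emptyset$. Since $|Y|\ge e^{-(1+\beta)\sigma}$, this forces $\sigma'-s^*\to\infty$. So $E_{P^0}$ does drop by $J_0/2-o(1)$. Taking $P^0=P$ proves the last assertion of the proposition.

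\textbf{Step 4: induction on the order.} Suppose $\#Z\to\infty$. From families of real numbers whose size tends to infinity, one can extract subfamilies whose size still tends to infinity and which have this property: in any triple, two numbers differ by $o(1)$ times the diameter of the triple. Indeed, cut the range into $m$ equal parts, keep the most populated part, record a number farthest from it, and repeat, with $m\to\infty$ slowly.

Do this for each of the two null coordinates of the points $\widetilde P'$, and keep any fixed number of the remaining points. In a frame centered on $\Pi\cap\HH$, their displacements from a given point have at most two finite limits in each null coordinate. So they have at most four finite limits.

We show by induction that a group of order $k$ among these points has at most $5^{k^2}$ members. There is no group of order less than $2$. Let $P^0$ be the member with the largest time $s^*$. Sort the members by $I(P')$ and by the limits of $\widetilde P'-\widetilde P^0$ in the frames $(s^*,h^i(s^*))$, $i\in I(P')$. There are at most $5^k$ classes. Within a class,
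\[
e^{s^*}|\widetilde P''-\widetilde P'|_{h^i(s^*)}\to0\quad\text{for }i\in I(P').
\]
By the claim and Lemma \ref{core}(ii), the cores of its members at time $s^*+\lambda_n$ lie within $C\lambda_n$ of these centers, if $\lambda_n\to\infty$ slowly. So a class with at least two members is a group just after $s^*$. Its order is at most $k-1$, by the choice of $P^0$. This completes the induction.

The order is bounded by Proposition \ref{apriori}, while the number of points kept is arbitrary. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 2)]
Let $\sigma_0$ be a large integer. Let $F\subset S$ be a Borel set of diameter at most $e^{-\sigma_0}$ whose points are flat at all integers $\sigma\ge\sigma_0$. We show that $F$ is rectifiable and
\begin{equation}\label{piece}
\mathcal H^{N-1}(F)\le Ce^{-(N-1)\sigma_0}.
\end{equation}
Split $F$ into a bounded number of Borel parts. By \eqref{angle}, we may assume that all the planes $V_{P,\sigma}$ with $P\in F$ and $\sigma\ge\sigma_0$ are close to one plane $V_0$. Let $\pi$ be the Euclidean projection onto $V_0$. Then
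\[
|\pi Y|\le|Y|/4\quad\Longrightarrow\quad\dist(Y,V_{P,\sigma})\ge|Y|/2.
\]

We first bound the fibers of $\pi|_F$. Put $\sigma_{j+1}=\lfloor(1+\beta/2)\sigma_j\rfloor$. Partition a finite subset of a fiber successively into cells of diameter at most $e^{-\sigma_j}$. A cell of level $j$ is split only if its diameter exceeds $e^{-\sigma_{j+1}}$. In that case we assign its points to the nearest point of a maximal $\frac12e^{-\sigma_{j+1}}$-separated subset. By Proposition \ref{sheets} this produces at most $M_0$ cells.

Every point $P$ of a cell that is split has another point of the cell at distance at least $\frac12e^{-\sigma_{j+1}}$. So $E_P$ drops by at least $J_0/4$ on $[\sigma_j/2,2\sigma_j]$. These intervals have bounded overlap, so each point lies in a bounded number of cells that are split. Hence every fiber has at most $M_1$ points, with $M_1$ independent of $\sigma_0$.

Next, partition $F$ into countably many Borel sets $F_i$ with the following property: for some integer $j\geq\sigma_0$ depending on $i$,
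\[
\operatorname{diam}F_i\le e^{-j},\qquad E_P(j/2)-\Theta(P)<J_0/4\quad\text{on }F_i.
\]
By the last assertion of Proposition \ref{sheets}, $|\pi(P'-P)|\ge|P'-P|/4$ on $F_i$. So $F_i$ is a Lipschitz graph over $\pi(F_i)$, and
\[
\mathcal H^{N-1}(F)\le4^{N-1}\int_{V_0}\sum_i1_{\pi(F_i)}\le CM_1e^{-(N-1)\sigma_0}.
\]
This proves \eqref{piece}.

By Proposition \ref{saving}, the points of $S$ that fail to be flat at infinitely many integers form an $\mathcal H^{N-1}$-null set. Fix a large $\sigma_*$. The points that are flat at all integers $\sigma\ge\sigma_*$ have finite measure by \eqref{piece}. Those whose last non-flat integer is $\sigma\ge\sigma_*$ have measure at most $Ce^{-\theta_1\sigma}$, by Proposition \ref{saving} and \eqref{piece} with $\sigma_0=\sigma+1$. Summing over $\sigma$ shows that $S$ is rectifiable and has finite measure. Projecting to $\R^N$ completes the proof.
\end{proof}

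\section{Appendix}

\begin{proof}[Proof of Proposition \ref{apriori}]
Recall that $v=0$ for $s\le-C$. Put
\[
K(s)=\int_{-\infty}^s\|v_s\|_2^2,\qquad I(s)=\tfrac12\|v\|_2^2+\tfrac\gamma2\int_{-\infty}^s\|v\|_2^2,\qquad E^0=\tfrac12\|v_s\|_2^2+J(v).
\]
Then $I'=(v,v_s)+\gamma\int_{-\infty}^s(v,v_s)$, so $I'^2\le2I(\|v_s\|_2^2+\gamma K)$. Also
\[
I''=\tfrac{p+3}2\|v_s\|_2^2+\tfrac{p-1}2\|v\|^2-(p+1)E^0+(g,v).
\]
For each $\ep>0$ we have $E^0\le C_\ep-(1-\ep)\gamma K$. Since $p+1>\frac{p+3}2$,
\begin{equation}\label{virial}
I''\ge\tfrac{p+3}2(\|v_s\|_2^2+\gamma K)+cK+c\|v\|^2-C_0-C_0\|g\|_2^2.
\end{equation}

Suppose $cK\ge C_0+1$ at some time. Let $\tilde I=I+C_0\int_s^\infty(r-s)\|g(r)\|_2^2dr$. For large $s$ we have $\tilde I''\ge1$, hence $0<\tilde I'\le I'$ and $\tilde I\tilde I''\ge\frac{p+3}4\tilde I'^2$. So $\tilde I^{-(p-1)/4}$ is positive, concave and strictly decreasing on a half line. This is impossible. Thus $K\le C$.

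Multiply \eqref{virial} by the square of a cutoff $\chi(s)$. This gives
\[
c\int\chi^2\|v\|^2\le C+\int(\gamma\chi^2-2\chi\chi')(v,v_s)\le C+C\Big(\int\chi^2\|v\|^2\Big)^{1/2}.
\]
So $v$ is bounded in $H^1((s,s+1)\times\HH)$. It is then bounded in $L^{p+1}$ of this slab, because $p+1<\frac{2(N+1)}{N-1}$. For $r=\frac{p+3}2$ we have $|\partial_s|v|^r|\le r|v|^{(p+1)/2}|v_s|$. Hence $\sup_s\|v\|_r\le C$.

Interpolate between $L^r$ and $L^{2N/(N-2)}$, using a large exponent instead of the latter when $N=2$. This gives $\|v\|_{p+1}^{p+1}\le C\|v\|^b$, where $b<2$ since $p<\frac{N+3}{N-1}$. The bound $E^0\le C$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{decomp}]
Write $v_n(s)=v_{P_n}(s_n+s)$. Let $\bar v_n=\int\chi v_n\,ds$, where $\chi\ge0$ is a test function of integral one. On the support of $\chi$, $v_n-\bar v_n\to0$ uniformly in $L^2$, and so in $L^{2p}$. Averaging \eqref{kg} gives $A\bar v_n-f(\bar v_n)\to0$ in $L^2$. Testing \eqref{kg} with $\chi v_n$ gives
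\[
E_{P_n}(s_n)=\tfrac{p-1}{2(p+1)}\|\bar v_n\|_{p+1}^{p+1}+o(1).
\]

The rest is the usual extraction of profiles; compare \cite{BS}. Suppose $\phi^1,\dots,\phi^k$ are weak limits of $\bar v_n\circ\Lambda_n^i$, with mutually diverging centers, and let $r_n$ be the remainder. Then
\[
\|\bar v_n\|^2=\sum\|\phi^i\|^2+\|r_n\|^2+o(1),\qquad\|r_n\|^2=\int f(\bar v_n)r_n+o(1).
\]
If the largest mass of $r_n$ tends to $0$, then $\|r_n\|_{p+1}\to0$ by \eqref{small}, so $\|r_n\|\to0$ and we are done. Otherwise $r_n$ has a nonzero weak limit about new centers, which diverge from the previous ones. This limit is a further profile. Each profile has norm at least $\|Q\|$, so the process stops. The argument for entire solutions is the same, since their energy is bounded and monotone.
\end{proof}

\end{document}
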